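# Semidefinite Feasibility and Matrix Norm Regression in $n^{1/3}$ Least Squares Solves

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many linear systems must be solved to minimize a matrix norm over an affine space. This class of problems contains spectral norm regression, nuclear norm minimization, and semidefinite feasibility with a trace constraint.

For vectors, multiplicative weights with width reduction needs about $n^{1/3}$ solves. For $n\times n$ matrices, the best bounds we know of have remained at $\sqrt n$, even for constant accuracy.

We give a deterministic $(1+\epsilon)$-approximation for the spectral and nuclear norms that uses $\tilde O((n/\epsilon)^{1/3}+1/\epsilon)$ weighted least squares solves, with no dependence on the conditioning of the input. We also minimize Schatten $p$-norms, $2<p<\infty$, to high accuracy with $O_p(n^{(p-2)/(3p-2)}\log^2(n/\epsilon))$ solves.

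## 1 Introduction

Many questions in control, statistics and quantum information ask for a small matrix in a given affine space. When size is measured by the largest singular value, the problem reads

$$\min_{x\in\mathbb R^d}\Big\|A_0+\sum_i x_iA_i\Big\|_\infty .$$

Its dual minimizes the sum of the singular values, or nuclear norm, subject to linear equations. The dual already captures semidefinite programming.

**Fact 1.1.** A symmetric matrix $F$ of trace one has nuclear norm $1+2\operatorname{tr}F_-$, where $F_-$ is its negative part. In particular, $F$ is positive semidefinite exactly when its nuclear norm is one.

Algorithms whose guarantees do not depend on the conditioning of the $A_i$ usually solve a linear system in each iteration. Interior point methods need about $\sqrt n$ iterations. So do first order methods that are preconditioned by the Frobenius norm.

For vectors this barrier was passed fifteen years ago. Christiano et al. [CKMST11] approximated maximum flows with about $n^{1/3}$ quadratic minimizations. Chin, Mądry, Miller and Peng [CMMP13] showed that the method is not specific to graphs and extended it to sums of Euclidean norms. Their analysis combines two potentials:

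- A Kullback–Leibler potential shows that reweighting converges when the iterates have small *width*, meaning that no term is too large.
- The value of the quadratic problem moves in only one direction, and it jumps at each iterate of large width. Such iterates are therefore rare.

To our knowledge it has remained open whether any exponent below $1/2$ is possible for matrices. There is a concrete obstacle. The second potential needs monotone weights, while the first suggests matrix exponentials as weights, and $A\preceq B$ does not imply $e^A\preceq e^B$.

We show that the exponent $1/3$ holds for matrices too. We keep both potentials, but give each its own weight matrix. The exponential weights only propose a direction. The least squares weights are a running sum of these directions, with coefficients chosen by line search, so they are monotone by construction. The resulting bound is polynomially below $\sqrt n$ whenever $\epsilon\ge n^{-1/2+c}$ for a constant $c>0$.

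Section 2 defines the problems. Section 3 lists applications, and Section 4 reviews earlier algorithms. Section 5 gives an approximate algorithm for the spectral and nuclear norms and an almost-exact algorithm for Schatten norms. Their proofs are in the appendices.

## 2 Background and Formulations

We write $\|M\|_p$ for the $\ell_p$ norm of the singular values of $M$, and $\langle M,M'\rangle=\operatorname{tr}M^TM'$. Thus $\|\cdot\|_\infty$, $\|\cdot\|_2$ and $\|\cdot\|_1$ are the spectral, Frobenius and nuclear norms. The notation $\tilde O$ hides powers of $\log(n/\epsilon)$, and $0<\epsilon\le 1$ throughout.

**Definition 2.1.** Let $A_1,\dots,A_d$ be linearly independent $n_1\times n_2$ matrices, and let $n=n_1+n_2$. Let $2<p\le\infty$ and $1/p+1/q=1$.

- The **regression problem** is, given $A_0$, to minimize $\|A_0+\sum_i x_iA_i\|_p$.
- The **recovery problem** is, given $b\neq0$, to minimize $\|F\|_q$ subject to $\langle A_i,F\rangle=b_i$ for all $i$.

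We replace each matrix $M$ by its dilation

$$\hat M=\begin{pmatrix}0&M\\ M^T&0\end{pmatrix}.$$

This multiplies $\|\cdot\|_p$ by the fixed factor $2^{1/p}$. Regression then becomes minimization over an affine space $\mathcal A$ of symmetric $n\times n$ matrices. Every $X\in\mathcal A$ satisfies $\operatorname{tr}X=0$ and $\|X\|_\infty=\lambda_{\max}(X)$.

### 2.1 Quadratic Minimization and Solving Linear Systems

For a positive semidefinite (PSD) matrix $W$ and a symmetric matrix $X$, let $\|X\|_W^2=\operatorname{tr}(WX^2)$. This defines a seminorm, which is monotone in $W$. For $W\succ0$, the quadratic problem is

$$E(W)=\min_{X\in\mathcal A}\|X\|_W^2 ,$$

and $X(W)$ denotes its minimizer. Computing $X(W)$ takes one $d\times d$ linear system, whose matrix has entries $\operatorname{tr}(W\hat A_i\hat A_j)$. We call this a **solve**. The same matrix serves for spaces of the form $\{\sum_i x_i\hat A_i: b^Tx=1\}$.

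As in [CMMP13], we treat solves as a black box and assume exact arithmetic. The remaining work per solve consists of forming linear combinations of the $A_i$, together with $O(1)$ products and eigendecompositions of $n\times n$ matrices.

**Lemma 2.2.** Let $W\succ0$.

1. Every $X'\in\mathcal A$ satisfies $\|X'\|_W^2=E(W)+\|X'-X(W)\|_W^2$.
2. Every $X'\in\mathcal A$ satisfies $\|X'\|_\infty^2\ge E(W)/\operatorname{tr}W$.
3. For symmetric $\Delta$ and $Z$, we have $\langle\Delta,Z\rangle^2\le\operatorname{tr}(\Delta W^{-1}\Delta)\,\|Z\|_W^2$.

*Proof.* Part 1 is the Pythagorean theorem for the inner product $\operatorname{tr}(WXX')$. Part 2 follows from $X'^2\preceq\|X'\|_\infty^2I$. Part 3 is the Cauchy–Schwarz inequality for $W^{-1/2}\Delta$ and $W^{1/2}Z$. ∎

By Part 2, a weight matrix with $E(W)>\operatorname{tr}W$ certifies that the minimum spectral norm exceeds one.

## 3 Applications

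The following are consequences of Theorems 5.3 and 5.6 below.

### 3.1 Semidefinite Programming

Consider symmetric equations $\langle A_i,F\rangle=b_i$, one of which is $\operatorname{tr}F=1$. A target value for a linear objective can be included as a further equation.

**Corollary 3.1.** With $\tilde O((n/\epsilon)^{1/3}+1/\epsilon)$ solves, we can either conclude that the equations have no PSD solution, or find a symmetric $F$ that satisfies them exactly and has $\operatorname{tr}F_-\le\epsilon/2$.

*Proof.* Approximate the recovery problem with $q=1$ and symmetrize the output. If a PSD solution exists, then the optimum is one, and Fact 1.1 gives $\operatorname{tr}F_-\le\epsilon/2$. So an output that violates this bound rules out a PSD solution. ∎

Likewise, apply spectral regression to $2F-I$. This either finds $F$ in a given affine space with $-\epsilon I\preceq F\preceq(1+\epsilon)I$, or rules out $0\preceq F\preceq I$.

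### 3.2 Low-Rank Recovery

Nuclear norm minimization is the standard relaxation of rank minimization [RFP10]. Our guarantee for it needs no incoherence, restricted isometry or null space assumption. For Schatten $q$-norms with $1<q<2$, we obtain high accuracy with $\tilde O_q(n^{(2-q)/(2+q)})$ solves.

### 3.3 Distributed Averaging

Xiao and Boyd [XB04] choose the edge weights of an averaging scheme by minimizing the spectral norm of an affine matrix function. This is our regression problem, with one variable per edge and $n$ equal to twice the number of vertices.

## 4 Previous Algorithmic Results

### 4.1 Interior Point Methods

The log-determinant barrier solves semidefinite programs in $\tilde O(\sqrt n)$ iterations [NN94]. Later work reduced the cost of an iteration while keeping this count [JKLPS20]. Vladu [Vla25] reached $\tilde O(n^{1/3})$ iterations for two vector problems involving M-matrices. Extending such speedups to other problems treated by interior point methods is raised as a research direction in [ABJS24].

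### 4.2 First Order Methods

Nesterov's smoothing technique minimizes the spectral norm to relative accuracy $\epsilon$ in $\tilde O(\sqrt n/\epsilon)$ iterations [Nes07]. For Schatten norms, the analogous distortion from the Frobenius norm is $n^{1/2-1/p}$. We know of no earlier algorithm for them with a smaller exponent.

Matrix multiplicative weights [TRW05, AK07] can use far fewer iterations. However, its usual guarantee satisfies the linear equations only approximately, with an error that depends on their scaling.

### 4.3 Width Reduction

The algorithm of [CMMP13] uses $\tilde O(k^{1/3}\epsilon^{-8/3})$ solves for a sum of $k$ norms. For $\ell_\infty$ regression, the bound was improved to about $n^{1/3}\epsilon^{-2/3}$ [EV19, CJJ+20]. For $\ell_p$ regression, high accuracy takes about $n^{(p-2)/(3p-2)}$ solves [AKPS19]. Lewis weights replace $n$ by $d$ in these bounds [JLS22], and they extend to groups of coordinates [MP26].

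All of these results concern vectors. The role of monotone weights is discussed in [AJK24], whose non-monotone variant, designed for sketching, takes $n^{2/5}$ iterations.

The closest analyses to ours are [CMMP13] and [EV19]. From the latter we take the idea of comparing the gain in $E(W)$ with the added weight. We also borrow iterative refinement from [AKPS19], and a telescoping log-determinant bound familiar from online learning [HAK07].

### 4.4 Iteratively Reweighted Least Squares

Reweighted least squares has long been used for nuclear norm minimization [FRW11]. Its convergence rates were recently studied in [KMS26]. We are not aware of a bound in this line of work that is below $\sqrt n$ for all inputs.

## 5 Solving Matrix Norm Problems Using Quadratic Minimizations

Both algorithms maintain a weight matrix $W\succ0$ and a number $\mu$, the total price paid for it. We call

$$\Psi=\mu-E(W)$$

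the **deficit**. Prices are chosen so that $\|X^*\|_W^2\le\mu$ for every solution $X^*$ of the kind we seek. A negative deficit therefore proves that no such solution exists. The following routine is used in both algorithms.

**Lemma 5.1 (Reweight).** Let $\Psi\ge0$, $0<\xi\le1$, and $0\preceq Y\preceq\Lambda W$ with $\Lambda\ge1$. Using $O(\log(3\Lambda(\Psi+1)/\xi^2))$ solves, $\mathrm{Reweight}(Y,\xi)$ finds $\lambda\ge0$ such that $W'=W+\lambda Y$ and $\mu'=\mu+\lambda$ satisfy the following.

1. The new deficit obeys $\Psi'\le\Psi-\|X(W')-X(W)\|_W^2$.
2. Either $\Psi'<0$, or $\|X(W')\|_Y\le1+\xi$.

The routine thus enforces any one quadratic constraint, and the deficit falls by the squared distance that the iterate moves. Nothing is assumed about how $Y$ relates to earlier directions.

### 5.1 Approximate Algorithm

For the spectral norm we take $\mu=\operatorname{tr}W$, so directions have trace one. The algorithm tests whether the optimum is at most one.

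It works in phases. Each phase starts from a point $\bar X$ with $\|\bar X\|_\infty\le1+\delta$ and ends with $\delta$ halved. Width is measured against the padded slack $R=(1+2\delta)I-\bar X$. The parameters are

$$\rho=(n/\epsilon)^{1/3}+2/\epsilon,\qquad L=\ln(4n),\qquad T=1+\lceil8\rho L\rceil,\qquad \gamma=\frac4{T-1},\qquad \xi=\frac1T .$$

**Algorithm 1: ApproxSpectralRegression.** The symbol $X$ always means $X(W)$ for the current $W$. The algorithm stops and returns $W$ as soon as $E(W)>\operatorname{tr}W$.

1. Set $W\leftarrow I$, $\bar X\leftarrow X(I)$ and $\delta\leftarrow\sqrt n$.
2. While $\delta>\epsilon$:
   - (a) Set $R\leftarrow(1+2\delta)I-\bar X$, $S_0\leftarrow R$ and $P_0\leftarrow I$.
   - (b) For $t=1,\dots,T$:
     - (i) Let $Y$ be $R^{-1/2}P_{t-1}R^{-1/2}$, scaled to trace one. Call $\mathrm{Reweight}(Y,\xi)$.
     - (ii) While some unit vector $v$ has $v^T(X-I)v>\rho\,v^TRv$, call $\mathrm{Reweight}(vv^T,\xi)$ and then $\mathrm{Reweight}(Y,\xi)$.
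     - (iii) Set $X_t\leftarrow X$, $\;S_t\leftarrow S_{t-1}+\gamma(I-X_t)$, and $P_t\leftarrow\exp\big(\rho^{-1}R^{-1/2}\sum_{s\le t}(X_s-I)R^{-1/2}\big)$.
     - (iv) Set $W\leftarrow W+\gamma S_{t-1}^{-1}$.
   - (c) Set $\bar X\leftarrow\frac13\big(\bar X+\frac\gamma T\sum_{t=1}^T(T-t)X_t\big)$ and $\delta\leftarrow\delta/2$.
3. Return $\bar X$.

The matrix $\log P_t$ takes the place of the logarithms of the weights in the potential of [CMMP13]. It records the accumulated violation in each direction, and it is bounded above through the total weight $\operatorname{tr}P_t$.

We call each execution of the loop body in (ii) a **rejection**. Rejections are paid for by the deficit. Step (iv) ensures that directions with little slack carry large weight in the next phase, which makes a rejection along them more profitable.

**Theorem 5.2.** Algorithm 1 uses $O(\rho\log^3(n/\epsilon))$ solves. It returns either $\bar X\in\mathcal A$ with $\|\bar X\|_\infty\le1+\epsilon$, or $W\succ0$ with $E(W)>\operatorname{tr}W$.

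Appendix A contains the proof. A search over the threshold, combined with duality, then gives our main result (Appendix C).

**Theorem 5.3.** Spectral norm regression and nuclear norm recovery can each be approximated deterministically within a factor $1+\epsilon$ using

$$O\Big(\big((n/\epsilon)^{1/3}+1/\epsilon\big)\log^4(n/\epsilon)\Big)$$

solves. For $\epsilon\ge n^{-1/2}$ this is $\tilde O((n/\epsilon)^{1/3})$.

### 5.2 Almost-Exact Algorithm

Now fix $2<p<\infty$. Let $f(X)=\|X\|_p^p$, so that $\nabla f(X)=p|X|^{p-2}X$. Define

$$\beta(X,\Delta)=f(X+\Delta)-f(X)-\langle\nabla f(X),\Delta\rangle,\qquad Q(X,\Delta)=\|\Delta\|^2_{|X|^{p-2}}+\|\Delta\|_p^p .$$

Iterative refinement [AKPS19] rests on a two-sided estimate of $\beta$. We prove the matrix form of this estimate.

**Lemma 5.4.** There is a constant $C=C(p)\ge1$ such that $Q/C\le\beta\le CQ$ for all symmetric $X$ and $\Delta$.

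It then suffices to solve a residual problem within a constant factor.

**Lemma 5.5.** There is a constant $C'=C'(p)$ with the following property. Let $\mathcal B$ be an affine space of symmetric $n\times n$ matrices, and let $V\succeq0$. With $O_p(n^{(p-2)/(3p-2)}\log n)$ solves over $\mathcal B$, we can do one of two things:

- find $Z\in\mathcal B$ with $\|Z\|_V\le3$ and $\|Z\|_p\le C'$; or
- conclude that no $Z^*\in\mathcal B$ has $\|Z^*\|_V\le1$ and $\|Z^*\|_p\le1$.

**Theorem 5.6.** For $2<p<\infty$, Schatten $p$-norm regression and Schatten $q$-norm recovery can each be approximated deterministically within a factor $1+\epsilon$ using $O_p(n^{(p-2)/(3p-2)}\log n\,\log(n/\epsilon))$ solves.

The two lemmas and the regression bound are proved in Appendix B. Recovery is handled in Appendix C.

## 6 Remarks

Diagonal matrices give back $\ell_\infty$ and $\ell_p$ regression. Our exponents of $n$ match those of the vector algorithms in Section 4.3, so the passage to matrices costs nothing in the exponent.

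The results have three limitations. First, Theorem 5.3 meets the interior point bound at $\epsilon=n^{-1/2}$, so it does not improve high-accuracy semidefinite programming. Second, we count solves and make no claim about sequential time on dense inputs, where inverse maintenance lets other methods share work between iterations. Third, we have neither analyzed inexact solves nor run experiments.

## References

- [ABJS24] D. Adil, B. Bullins, A. Jambulapati, A. Sidford. Convex optimization with $p$-norm oracles. arXiv:2410.24158.
- [AJK24] D. Adil, S. Jiang, R. Kyng. Acceleration meets inverse maintenance: faster $\ell_\infty$-regression. arXiv:2409.20030.
- [AK07] S. Arora, S. Kale. A combinatorial, primal-dual approach to semidefinite programs. STOC 2007.
- [AKPS19] D. Adil, R. Kyng, R. Peng, S. Sachdeva. Iterative refinement for $\ell_p$-norm regression. SODA 2019.
- [Bha97] R. Bhatia. *Matrix Analysis*. Springer, 1997.
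- [CJJ+20] Y. Carmon, A. Jambulapati, Q. Jiang, Y. Jin, Y. T. Lee, A. Sidford, K. Tian. Acceleration with a ball optimization oracle. NeurIPS 2020.
- [CKMST11] P. Christiano, J. Kelner, A. Mądry, D. Spielman, S.-H. Teng. Electrical flows, Laplacian systems, and faster approximation of maximum flow in undirected graphs. STOC 2011.
- [CMMP13] H. H. Chin, A. Mądry, G. Miller, R. Peng. Runtime guarantees for regression problems. ITCS 2013; arXiv:1110.1358.
- [DK70] C. Davis, W. Kahan. The rotation of eigenvectors by a perturbation III. SIAM J. Numer. Anal., 1970.
- [EV19] A. Ene, A. Vladu. Improved convergence for $\ell_\infty$ and $\ell_1$ regression via iteratively reweighted least squares. ICML 2019.
- [FRW11] M. Fornasier, H. Rauhut, R. Ward. Low-rank matrix recovery via iteratively reweighted least squares minimization. SIAM J. Optim., 2011.
- [HAK07] E. Hazan, A. Agarwal, S. Kale. Logarithmic regret algorithms for online convex optimization. Machine Learning, 2007.
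- [JKLPS20] H. Jiang, T. Kathuria, Y. T. Lee, S. Padmanabhan, Z. Song. A faster interior point method for semidefinite programming. FOCS 2020.
- [JLS22] A. Jambulapati, Y. P. Liu, A. Sidford. Improved iteration complexities for overconstrained $p$-norm regression. STOC 2022.
- [KMS26] C. Kümmerle, T. Masak, D. Stöger. Tight majorizations and convergence rates of nuclear norm minimization IRLS. arXiv:2608.23765.
- [McC67] C. McCarthy. $c_p$. Israel J. Math., 1967.
- [MP26] N. S. Manoj, K. K. Patel. Distributionally robust linear regression with block Lewis weights. arXiv:2607.00252.
- [Nes07] Y. Nesterov. Smoothing technique and its applications in semidefinite optimization. Math. Program., 2007.
- [NN94] Y. Nesterov, A. Nemirovskii. *Interior-Point Polynomial Algorithms in Convex Programming*. SIAM, 1994.
- [RFP10] B. Recht, M. Fazel, P. Parrilo. Guaranteed minimum-rank solutions of linear matrix equations via nuclear norm minimization. SIAM Review, 2010.
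- [TRW05] K. Tsuda, G. Rätsch, M. Warmuth. Matrix exponentiated gradient updates for on-line learning and Bregman projection. JMLR, 2005.
- [Vla25] A. Vladu. Breaking the barrier of self-concordant barriers: faster interior point methods for M-matrices. arXiv:2504.20619.
- [XB04] L. Xiao, S. Boyd. Fast linear iterations for distributed averaging. Systems & Control Letters, 2004.

## Appendix A: Analysis of the Approximate Algorithm

We begin with the line search.

**Proof of Lemma 5.1.** Write $W_\lambda=W+\lambda Y$, $X_\lambda=X(W_\lambda)$ and $a(\lambda)=\|X_\lambda\|_Y$. For $\lambda'=\lambda+h$ with $h\ge0$, Lemma 2.2(1) gives

$$E(W_{\lambda'})=E(W_\lambda)+\|X_{\lambda'}-X_\lambda\|^2_{W_\lambda}+h\,a(\lambda')^2. \tag{1}$$

In particular, the deficit at $\lambda$ equals

$$\Psi-\|X_\lambda-X_0\|_W^2-\lambda\,(a(\lambda)^2-1).$$

So Part 1 holds whenever $\lambda=0$ or $a(\lambda)\ge1$.

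If $a(0)\le1+\xi$, return $0$. Otherwise let $\bar\lambda=(\Psi+1)/\xi$. If $a(\bar\lambda)\ge1$, return $\bar\lambda$. In this case either $a(\bar\lambda)\le1+\xi$, or the new deficit is at most $\Psi-2\xi\bar\lambda<0$.

In the remaining case, bisect $[0,\bar\lambda]$. Keep endpoints with $a(\lambda)\ge1>a(\lambda')$, and continue until $h=\lambda'-\lambda\le\xi/(3\Lambda)$. Return $\lambda$.

Write $a=a(\lambda)$ and $a'=a(\lambda')$. Evaluating the quadratic for $W_{\lambda'}$ at $X_\lambda$ gives $E(W_{\lambda'})\le E(W_\lambda)+ha^2$. Combining this with (1) and $Y\preceq\Lambda W_\lambda$,

$$(a-a')^2\le\|X_{\lambda'}-X_\lambda\|_Y^2\le\Lambda h\,(a^2-a'^2).$$

Hence $a-a'\le\frac\xi3(a+a')$. It follows that $a\le\frac{1+\xi/3}{1-\xi/3}\le1+\xi$. ∎

Step (iv) adds weight without a line search, so it may raise the deficit. The next lemma bounds the increase. Here $\Psi(W)=\operatorname{tr}W-E(W)$.

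**Lemma A.1.** Let $0\preceq\Delta\preceq W/2$ and $D=I-X(W)$. Then

$$\Psi(W+\Delta)\le\Psi(W)+2\langle\Delta,D\rangle-\tfrac12\|D\|_\Delta^2+2\operatorname{tr}(\Delta W^{-1}\Delta).$$

*Proof.* Let $X'=X(W+\Delta)$ and $Z=X'-X(W)$. Then $X'^2-I=(D-Z)^2-2(D-Z)$. By Lemma 2.2(1),

$$-\Psi(W+\Delta)=-\Psi(W)+\|Z\|_W^2+\|D-Z\|_\Delta^2-2\langle\Delta,D\rangle+2\langle\Delta,Z\rangle .$$

We have

$$\|D-Z\|_\Delta^2\ge\tfrac12\|D\|_\Delta^2-\|Z\|_\Delta^2\ge\tfrac12\|D\|_\Delta^2-\tfrac12\|Z\|_W^2 .$$

By Lemma 2.2(3), $\frac12\|Z\|_W^2+2\langle\Delta,Z\rangle\ge-2\operatorname{tr}(\Delta W^{-1}\Delta)$. Substituting these two bounds proves the claim. ∎

The invariant at the start of a phase is

$$\bar X\in\mathcal A,\qquad\|\bar X\|_\infty\le1+\delta,\qquad W\succeq R^{-1}. \tag{2}$$

It implies $R\succeq\delta I$. Since $W$ only grows, both $W\succeq R^{-1}$ and $W\succeq I$ hold throughout the phase. In particular, every call to Reweight may take $\Lambda=1$.

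In every phase $\delta>\epsilon$, and also $L>2$. The parameters therefore satisfy

$$\rho\delta\ge2,\qquad\gamma\rho L\le\tfrac12,\qquad\gamma\le\min\{\delta/8,\,1/4\},\qquad4\le\gamma T\le5. \tag{3}$$

The behavior of the potentials is collected in one lemma.

**Lemma A.2.** Suppose that (2) holds at the start of a phase. Until the algorithm stops, the following statements hold.

1. $S_t\succeq R/2$ for every $t$.
2. Each rejection lowers $\Psi$ by at least $\epsilon\rho^2/4$.
3. The first $t$ executions of step (iv) in the phase raise $\Psi$ by at most $2n\ln(8/\epsilon)+5n$ in total, for every $t\le T$.
4. Invariant (2) holds at the start of the next phase.

**Proof of Part 1.** Define

$$D=I-X_t,\qquad U=\rho^{-1}R^{-1/2}DR^{-1/2},\qquad \tilde Y=R^{-1/2}P_{t-1}R^{-1/2}.$$

The loop in (ii) has ended, so $U\succeq-I$. We use the Golden–Thompson inequality $\operatorname{tr}e^{A+B}\le\operatorname{tr}(e^Ae^B)$ for symmetric $A,B$ [Bha97], and the bound $e^{-u}\le1-u+u^2$ for $u\ge-1$. These give

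$$\operatorname{tr}P_t-\operatorname{tr}P_{t-1}\le\langle P_{t-1},U^2-U\rangle=\frac{\langle\tilde Y,DR^{-1}D\rangle}{\rho^2}-\frac{\langle\tilde Y,D\rangle}{\rho}\le\frac{\langle\tilde Y,D^2-2D\rangle}{2\rho}.$$

The last step uses $R^{-1}\preceq I/\delta$ and $\rho\delta\ge2$.

Now $D^2-2D=X_t^2-I$. The last call before step (iii) was $\mathrm{Reweight}(Y,\xi)$, so $\langle Y,X_t^2-I\rangle\le3\xi$. Also $\operatorname{tr}\tilde Y\le\operatorname{tr}P_{t-1}/\delta$. Therefore

$$\operatorname{tr}P_t\le\Big(1+\frac{3\xi}{2\rho\delta}\Big)\operatorname{tr}P_{t-1}\le(1+1/T)\operatorname{tr}P_{t-1}.$$

It follows that $\operatorname{tr}P_t\le4n$ for all $t\le T$, and hence $\log P_t\preceq LI$. This says that $\sum_{s\le t}(X_s-I)\preceq\rho LR$. By (3), $S_t\succeq(1-\gamma\rho L)R\succeq R/2$. ∎

**Proof of Part 2.** Let $X$ and $X'$ be the iterates before and after $\mathrm{Reweight}(vv^T,\xi)$. Then $v^TX'v\le|X'v|\le1+\xi$. Since $\rho\,v^TRv\ge\rho\delta\ge2\xi$, we get

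$$v^T(X-X')v\ge\rho\,v^TRv-\xi\ge\tfrac12\rho\,v^TRv .$$

Apply Lemma 2.2(3) with $\Delta=vv^T$, and use $W^{-1}\preceq R$:

$$\|X-X'\|_W^2\ge\frac{(\rho\,v^TRv)^2}{4\,v^TW^{-1}v}\ge\frac{\rho^2\,v^TRv}4\ge\frac{\epsilon\rho^2}4 .$$

Lemma 5.1(1) finishes the proof. ∎

**Proof of Part 3.** Let $S=S_{t-1}$, $\Delta=\gamma S^{-1}$ and $D=I-X_t$. By Part 1,

$$\Delta\preceq2\gamma R^{-1}\preceq2\gamma W\preceq W/2 .$$

Since $X_t=X(W)$ when step (iv) begins, Lemma A.1 applies.

Put $U=\gamma S^{-1/2}DS^{-1/2}$, so that $S_t=S^{1/2}(I+U)S^{1/2}$. From $D\succeq-\rho R\succeq-2\rho S$ and (3), we get $U\succeq-I/2$. Moreover, $S^{-1}\preceq(2/\delta)I$, and so

$$\langle\Delta,D\rangle=\operatorname{tr}U,\qquad\operatorname{tr}U^2=\gamma^2\operatorname{tr}(S^{-1}DS^{-1}D)\le\frac{2\gamma}\delta\|D\|_\Delta^2\le\tfrac14\|D\|_\Delta^2 .$$

For the last term of Lemma A.1, $\Delta\preceq2\gamma W$ gives

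$$\operatorname{tr}(\Delta W^{-1}\Delta)\le2\gamma\operatorname{tr}\Delta\le4\gamma^2n/\delta\le\gamma n/2 .$$

We have $u-u^2\le\ln(1+u)$ for $u\ge-1/2$. So this execution of step (iv) raises $\Psi$ by at most

$$2\operatorname{tr}(U-U^2)+\gamma n\le2\,(\ln\det S_t-\ln\det S_{t-1})+\gamma n .$$

These bounds telescope. Matrices in $\mathcal A$ have trace zero, so $\operatorname{tr}S_t=n(1+2\delta+\gamma t)\le n(6+2\delta)$. By the inequality of arithmetic and geometric means, $\det S_t\le(6+2\delta)^n$. On the other hand, $\det S_0\ge\delta^n$. The total increase is thus at most $2n\ln(2+6/\delta)+\gamma Tn$, which is within the stated bound. ∎

**Proof of Part 4.** Let $\bar X'$ be the point defined in step (c). Since $\frac\gamma T\sum_t(T-t)=2$, it is a convex combination of points of $\mathcal A$. Direct summation gives

$$\bar S:=\frac1T\sum_{t=0}^{T-1}S_t=(3+2\delta)I-3\bar X' .$$

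By Part 1, $\bar S\succeq(\delta/2)I$. Hence $\bar X'\preceq(1+\delta/2)I$. The spectrum of $\bar X'$ is symmetric, so $\|\bar X'\|_\infty\le1+\delta/2$.

The next slack is $R'=(1+\delta)I-\bar X'$, and it satisfies $R'\succeq\bar S/3$. The matrix inverse is operator convex [Bha97]. At the end of the phase we therefore have

$$W\succeq\gamma\sum_{t=0}^{T-1}S_t^{-1}\succeq\gamma T\,\bar S^{-1}\succeq3\bar S^{-1}\succeq R'^{-1}.$$

This is (2) for the next phase. ∎

**Proof of Theorem 5.2.** If the algorithm does not stop at once, then $\|X(I)\|_2^2=E(I)\le n$. So (2) holds with $\delta=\sqrt n$ and $W=I$. By Lemma A.2(4), a returned point satisfies $\|\bar X\|_\infty\le1+\epsilon$.

There are $O(\log(n/\epsilon))$ phases. The deficit starts at no more than $n$, and Reweight never raises it. By Lemma A.2(3), step (iv) contributes $O(n\log^2(n/\epsilon))$ in total. The deficit is nonnegative until the algorithm stops. By Lemma A.2(2) and $\rho^3\ge n/\epsilon$, the number of rejections is therefore

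$$1+O\Big(\frac{n\log^2(n/\epsilon)}{\epsilon\rho^2}\Big)=O(\rho\log^2(n/\epsilon)).$$

The loop in (b) also runs $O(\rho\log^2(n/\epsilon))$ times in total. Both $\Psi$ and $1/\xi$ are polynomial in $n/\epsilon$, so each call to Reweight costs $O(\log(n/\epsilon))$ solves. ∎

## Appendix B: Analysis of the Almost-Exact Algorithm

**Proof of Lemma 5.4.** Let $X'=X+\Delta$. Choose orthonormal eigenbases with $Xu_i=x_iu_i$ and $X'v_j=y_jv_j$, and set $c_{ij}=\langle u_i,v_j\rangle^2$. The matrix $(c_{ij})$ is doubly stochastic, and

$$(u_i^T\Delta v_j)^2=c_{ij}(y_j-x_i)^2. \tag{4}$$

Consequently $\|\Delta\|^2_{|X|^{p-2}}=\sum_{i,j} c_{ij}|x_i|^{p-2}(y_j-x_i)^2$. The same formula holds for $X'$, with $|y_j|^{p-2}$ in place of $|x_i|^{p-2}$.

Expanding $\beta$ in the two bases and applying the scalar Taylor formula gives

$$\beta(X,\Delta)=p(p-1)\sum_{i,j}c_{ij}(y_j-x_i)^2\int_0^1(1-s)\,|x_i+s(y_j-x_i)|^{p-2}\,ds. \tag{5}$$

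*Lower bound.* The inequality $|x+s(y-x)|\ge|x|/2$ holds for $s\in[0,1/8]$ when $|y-x|\le4|x|$. Otherwise it holds for $s\in[1/2,1]$. So (5) is at least a constant times $\|\Delta\|^2_{|X|^{p-2}}$.

The Clarkson–McCarthy inequality [McC67] states that, for $p\ge2$,

$$f\Big(\frac{X+X'}2\Big)+f\Big(\frac{X-X'}2\Big)\le\frac{f(X)+f(X')}2 .$$

By convexity, $f(X+\Delta/2)\ge f(X)+\frac12\langle\nabla f(X),\Delta\rangle$. Together these give $\beta\ge2^{1-p}\|\Delta\|_p^p$. Averaging the two lower bounds shows $\beta\ge Q/C$.

*Upper bound.* By (5),

$$\beta\le p^2\big(\|\Delta\|^2_{|X|^{p-2}}+\|\Delta\|^2_{|X'|^{p-2}}\big).$$

It remains to bound the second term. We do this with an argument in the style of Davis and Kahan [DK70].

Fix $t>0$. Let $\Pi'$ project onto the $v_j$ with $|y_j|>t$, and let $\Pi$ project onto the $u_i$ with $|x_i|>t/2$. By (4),

$$\|\Pi'(I-\Pi)\|_2\le(2/t)\,\|\Pi'\Delta\|_2 .$$

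Split $\Delta=\Delta_{>}+\Delta_{\le}$ spectrally, where $\Delta_{>}$ contains the eigenvalues of magnitude above $t/4$. Then

$$\|\Pi'\Delta\|_2\le\|\Delta_>\|_2+\|\Pi\Delta_\le\|_2+\tfrac t4\|\Pi'(I-\Pi)\|_2\le\|\Delta_>\|_2+\|\Pi\Delta\|_2+\tfrac12\|\Pi'\Delta\|_2 .$$

Thus $\|\Pi'\Delta\|_2^2\le8\|\Delta_>\|_2^2+8\|\Pi\Delta\|_2^2$. Integrating this against $(p-2)t^{p-3}\,dt$ over $(0,\infty)$ gives

$$\|\Delta\|^2_{|X'|^{p-2}}\le8\cdot4^{p-2}\|\Delta\|_p^p+8\cdot2^{p-2}\|\Delta\|^2_{|X|^{p-2}},$$

which proves the upper bound. ∎

**Proof of Lemma 5.5.** Let $\kappa=n^{1-2/p}$, so that $\|Z\|_2^2\le\kappa\|Z\|_p^2$. Define $N(Z)=|Z|^{p-2}/\|Z\|_p^{p-2}$, with $N(0)=0$. Then

$$N(Z)\preceq I,\qquad\|Z\|_{N(Z)}=\|Z\|_p,\qquad\|Z'\|_{N(Z)}\le\|Z'\|_p ,$$

where the last bound is Hölder's inequality. Set

$$\rho=4\kappa^{(p-1)/(3p-2)},\qquad T=\lceil\rho^{p/(p-1)}\rceil .$$

All quadratic problems in this proof are over $\mathcal B$. Start with $W=V+I/\kappa$, $\mu=2$ and $\Sigma=0$. Repeat the following until $T$ iterates have been accepted, stopping early if $\Psi<0$.

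1. Call $\mathrm{Reweight}(\frac12(V+N(\Sigma)),1)$, and let $X=X(W)$.
2. If $\|X\|_p\le\rho$, accept $X$ and add it to $\Sigma$. Otherwise reject it and call $\mathrm{Reweight}(N(X),1)$.

Output $Z=\Sigma/T$.

*Early stopping.* Suppose that $Z^*$ exists. Every direction $Y$ used above has $\|Z^*\|_Y\le1$, and initially $\|Z^*\|_W^2\le2$. So $\|Z^*\|_W^2\le\mu$ always holds, and $\Psi$ cannot become negative.

*Number of solves.* Every direction satisfies $Y\preceq\kappa W$, and $\Psi\le2$ throughout. Each call therefore costs $O(\log n)$ solves.

After a rejection that does not stop the routine, the new iterate $X'$ has $\|X'\|_{N(X)}\le2$. Hence

$$\|X-X'\|_W^2\ge\|X-X'\|^2_{N(X)}/\kappa\ge(\rho-2)^2/\kappa .$$

So there are at most $1+8\kappa/\rho^2$ rejections. Both this number and $T$ are $O(\kappa^{p/(3p-2)})=O(n^{(p-2)/(3p-2)})$.

*Quality of the output.* An accepted $X$ has $\|X\|_V^2+\|X\|_{N(\Sigma)}^2\le8$. In particular, $\|Z\|_V\le3$ by convexity.

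Let $\sigma=\|\Sigma\|_p$ just before $X$ is added. By Cauchy–Schwarz, $\langle\nabla f(\Sigma),X\rangle\le3p\sigma^{p-1}$. Lemma 5.4 then gives

$$f(\Sigma+X)-f(\Sigma)\le3p\sigma^{p-1}+9C\sigma^{p-2}+C\rho^p .$$

Let $zT$ be the largest value of $\|\Sigma\|_p$ during the run. Sum the last inequality up to the step at which this value is attained, and use $\rho^p\le T^{p-1}$. This yields

$$z^p\le3pz^{p-1}+9Cz^{p-2}+C .$$

So $z$ is bounded by a constant $C'(p)$, and $\|Z\|_p\le C'$. ∎

**Proof of Theorem 5.6 for regression.** Let $X^*$ be optimal and $f^*=f(X^*)$. We maintain $X\in\mathcal A$ and a number $\nu\ge f(X)-f^*$.

Start with $X=X(I)$ and $\nu=f(X)$. If $\nu=0$, we are done. We have $\|X\|_p\le\|X\|_2\le\|X^*\|_2$, and so initially $\nu\le n^{p/2-1}f^*$.

In each round, let $g=\nabla f(X)$ and $s=(C\nu)^{1/p}$. Apply Lemma 5.5 to

$$\mathcal B=\{\Delta/s:\ X+\Delta\in\mathcal A,\ \langle g,\Delta\rangle=-\nu/2\},\qquad V=\frac{s^2}{C\nu}\,|X|^{p-2}.$$

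If $\mathcal B$ is empty, then $X$ is optimal. Otherwise a quadratic problem over $\mathcal B$ is one solve in the sense of Section 2.1.

Suppose that $f(X)-f^*\ge\nu/2$, and let $\Delta^*=X^*-X$. Then

$$-\langle g,\Delta^*\rangle\ge\nu/2+\beta(X,\Delta^*).$$

Choose $\theta\in(0,1]$ with $\langle g,\theta\Delta^*\rangle=-\nu/2$. By Lemma 5.4,

$$Q(X,\theta\Delta^*)\le\theta\,Q(X,\Delta^*)\le C\theta\,\beta(X,\Delta^*)\le C\nu .$$

So $Z^*=\theta\Delta^*/s$ lies in $\mathcal B$ and has $\|Z^*\|_V\le1$ and $\|Z^*\|_p\le1$. If the routine rules out such a matrix, we may therefore halve $\nu$.

If the routine returns $Z$, then $\Delta=sZ$ has $Q(X,\Delta)\le C''\nu$, where $C''=C(9+C'^p)$. With $\alpha=1/(4CC'')$, Lemma 5.4 gives

$$f(X+\alpha\Delta)\le f(X)-\alpha\nu/2+CC''\alpha^2\nu=f(X)-\alpha\nu/4 .$$

We move to this point. Since $f(X)-f^*\le\nu$, this happens at most $4/\alpha$ times for each value of $\nu$. After $O_p(\log(n/\epsilon))$ halvings, we have $\nu\le\epsilon f^*$. ∎

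## Appendix C: Other Variants

### C.1 From Decision to Optimization

We prove Theorem 5.3 for regression. Maintain $X\in\mathcal A$ and $W\succ0$, and put

$$u=\|X\|_\infty,\qquad\ell=\sqrt{E(W)/\operatorname{tr}W}.$$

By Lemma 2.2(2), the optimum lies in $[\ell,u]$. Start with $W=I$ and $X=X(I)$. Then either $X=0$, or $u/\ell\le\sqrt n$.

Run Algorithm 1 on $\mathcal A/\tau$, with $\tau=\sqrt{\ell u}$ and accuracy $\epsilon/4$. It gives either a new $X$ with $u\le(1+\epsilon/4)\tau$, or a new $W$ with $\ell>\tau$. In both cases the quantity $r=\ln(u/\ell)$ is replaced by a value at most $r/2+\epsilon/4$. After $O(\log(n/\epsilon))$ calls we have $u/\ell\le1+\epsilon$. ∎

### C.2 Nuclear Norm Recovery

We prove Theorem 5.3 for recovery. Apply Section C.1 to

$$\mathcal A=\Big\{\sum_i x_i\hat A_i:\ b^Tx=1\Big\}.$$

Every feasible $F$ has $\langle F,M\rangle=1$ for all $\hat M\in\mathcal A$. Conversely, this condition implies that $F$ is feasible. By duality of the spectral and nuclear norms, every feasible $F$ has $\|F\|_1\ge1/u$.

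For the final $W$, let $X=X(W)$ and $H=\frac12(WX+XW)$. The optimality of $X$ gives $\langle H,X'\rangle=E(W)$ for every $X'\in\mathcal A$. Also,

$$\|H\|_1\le\|W^{1/2}\|_2\,\|W^{1/2}X\|_2=\sqrt{E(W)\operatorname{tr}W}.$$

Let $H_{12}$ be the upper right block of $H$, and output $F=2H_{12}/E(W)$. Then $\langle F,M\rangle=1$ for all $\hat M\in\mathcal A$, so $F$ is feasible.

The dilation of $H_{12}$ is $\frac12(H-OHO)$, where $O=\operatorname{diag}(I,-I)$. Hence $2\|H_{12}\|_1\le\|H\|_1$. It follows that $\|F\|_1\le1/\ell\le(1+\epsilon)/u$. ∎

### C.3 Schatten Norm Recovery

We prove Theorem 5.6 for recovery. Use the space $\mathcal A$ of Section C.2, and let $M^*$ minimize $\|M\|_p$ over $\hat M\in\mathcal A$. For the analysis, rescale $b$ so that $\|M^*\|_p=1$.

Let $J(M)$ be obtained from $M$ by raising its singular values to the power $p-1$. The optimality condition for $M^*$ says that $F^*=J(M^*)$ has inner product one with every $M$ such that $\hat M\in\mathcal A$. So $F^*$ is feasible. It has $\|F^*\|_q=1$, and it is therefore optimal by Hölder's inequality.

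Use the regression algorithm to find $\hat M\in\mathcal A$ with $\|M\|_p^p\le1+\epsilon'$. Applying Lemma 5.4 at the optimum, where the gradient term vanishes, gives $\|M-M^*\|_p=O_p(\epsilon'^{1/p})$.

For any scalar function $\phi$, the eigenbasis calculation behind (4) gives

$$\|\phi(X)-\phi(X')\|_2^2=\sum_{i,j} c_{ij}\,(\phi(x_i)-\phi(y_j))^2 .$$

Apply this to the dilations of $M$ and $M^*$ with $\phi(x)=|x|^{p-2}x$, which is $O_p(1)$-Lipschitz on $[-2,2]$. We obtain

$$\big\|J(M)/\|M\|_p^p-F^*\big\|_2=O_p(\sqrt n\,\epsilon'^{1/p}).$$

Finally, project $J(M)/\|M\|_p^p$ orthogonally onto the linear equations. This takes one solve with $W=I$ and does not increase the Frobenius distance to $F^*$. The result is a feasible $F$ with $\|F-F^*\|_q=O_p(n\,\epsilon'^{1/p})$. Taking $\epsilon'$ to be a sufficiently small constant multiple of $(\epsilon/n)^p$ completes the proof. ∎
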